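\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SU}{\mathrm{SU(2)}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{\mathcal{T}\!\mathit{or}}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Khr}{Khr}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\num}{num}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Proj}{Proj}

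\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{innerthm}{Theorem}
\newenvironment{mythm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\newtheorem{innercor}{Corollary}
\newenvironment{mycor}[1]{\renewcommand\theinnercor{#1}\innercor}{\endinnercor}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{exmp}[theorem]{Example}

\title{Singular Instanton Homology of Tangle Sums and Arborescent Links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kronheimer and Mrowka's reduced singular instanton homology $I^\natural$ is the limit of a spectral sequence that starts at reduced Khovanov homology. We prove that over the field of two elements this spectral sequence collapses for every arborescent link. This determines $I^\natural$ with these coefficients for all such links, including all Montesinos and pretzel links. The proof rests on a formula for Conway's tangle sum at the level of Floer homology. To a tangle we attach a coherent sheaf on the cuspidal cubic curve, and we show that adding arborescent tangles corresponds to taking the derived tensor product of their sheaves. It follows that the instanton complex of an arborescent link never has smaller rank than its reduced Khovanov homology, as computations of Lobb and Zentner and of Smith had suggested.
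\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

For a link $L\subset S^3$ with a base point, Kronheimer and Mrowka define the reduced singular instanton homology $I^\natural(L)$ \cite{KM}. Its generators are accessible, since they are the points of a perturbed traceless $\SU$ character variety $R^\natural_\pi(L)$. Its differential counts instantons and is known in few cases. The pillowcase program of Hedden, Herald, and Kirk proposes to find the differential by cutting $L$ along Conway spheres \cite{HHK1,HHK2}. The natural test class consists of the arborescent links, which are assembled from rational tangles by tangle sums. Smith \cite{Smith} described the perturbed character variety of a tangle sum in terms of those of the summands, which gives the generators for these links. Smith also showed, using the pretzel knot $P(-2,3,5)$, that counting bigons between the resulting curves can give the wrong homology. The expected corrections, the bounding cochains of \cite{CHKK}, are not supplied by that construction.

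This article computes the homology for all arborescent links. Coefficients are in the field $\F$ of two elements throughout, as they are in the pillowcase program. Recall that there is a spectral sequence from the reduced Khovanov homology $\Khr(\ol L)$ of the mirror of $L$ to $I^\natural(L)$ \cite{KM}.

\begin{mythm}{\ref{thm:collapse}}
For every arborescent link $L$, the Kronheimer--Mrowka spectral sequence over $\F$ collapses at the Khovanov page. Thus $I^\natural(L;\F)\cong\Khr(\ol L;\F)$.
\end{mythm}

Kronheimer and Mrowka proved collapse for quasi-alternating links \cite{KM} and showed that it fails for the torus knot $T(4,5)$ \cite{KMfilt}. Lobb and Zentner proved rational collapse for the knots $P(-2,3,q)$ and restricted the possible differentials for other three-strand pretzel knots \cite{LZ}. The integral homology of $P(-2,3,q)$ and of some twisted torus knots is determined in \cite{DS,Wue}. The usual method is to show that the upper bound from Khovanov homology meets a lower bound from the Alexander polynomial. That method cannot apply to arborescent knots in general, since many of them, such as $P(-3,5,7)$ and the Conway knot, have trivial Alexander polynomial.

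Lobb and Zentner noticed in examples of pretzel knots that counting generators never improves on the Khovanov bound. Smith checked many more examples and suggested that the same is true of all arborescent knots \cite[Section 5]{Smith}. Theorem \ref{thm:collapse} confirms this.

\begin{mycor}{\ref{cor:count}}
Let $L$ be an arborescent link and $\pi$ a small perturbation for which $R^\natural_\pi(L)$ is nondegenerate. Then $|R^\natural_\pi(L)|\ge\dim\Khr(L;\F)\ge\rank\Khr(L;\Z)$.
\end{mycor}

The first step of the proof is to organize the homology of the fillings of a tangle. The groups $I^\natural(T(2,n))$ for $n>0$ form a ring, which turns out to be the homogeneous coordinate ring of the cuspidal cubic $C=\{y^2=x^3\}$. The homology groups of the integer fillings of a tangle $T$ form a module over this ring, and so define a coherent sheaf $\cF(T)$ on $C$. The next step is a sum formula for a class of sheaves that we call \emph{standard} (Definition \ref{def:standard}).

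\begin{mythm}{\ref{thm:sum}}
If $\cF(T)$ and $\cF(S)$ are standard, then
\[\cF(T+S)\cong\big(\cF(T)\otimes\cF(S)\big)\oplus\Tor_1\big(\cF(T),\cF(S)\big).\]
\end{mythm}

Twisting the ends of a tangle acts on its sheaf through autoequivalences of the derived category of $C$. An arborescent tangle $T$ therefore suggests a complex $E(T)$ of sheaves, built from $\cO_C$ by these autoequivalences and derived tensor products (Definition \ref{def:E}). The infinitesimal symmetries of $C$ in characteristic two force all the sheaves that arise to be standard, which gives the following.

\begin{mythm}{\ref{thm:formula}}
For every arborescent tangle $T$, both $I^\natural(\num T)$ and $\Khr(\num T)$ have the same dimension as the hypercohomology $\mathbb H^*(C,E(T))$.
\end{mythm}

Several ideas are borrowed. The category of tangles that we use follows Fukaya's proposal for 3-manifolds with boundary \cite{Fuk}, and is built from families of metrics as in \cite{KM,Bloom}. The cuspidal cubic appears in work of Lekili and Perutz as the curve attached to the formal $A_\infty$-algebra of two spherical objects meeting once \cite{LP}. Theorem \ref{thm:sum} is analogous to Hanselman and Watson's merge operation in bordered Floer homology \cite{HW}. Khovanov homology was related to the pillowcase in \cite{HHHK}, and Proposition \ref{prop:standard} plays the role of the linearity theorem of Kotelskiy, Watson, and Zibrowius \cite{KWZ}, although we use neither result.

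Characteristic two is essential at several points, and we make no claim about collapse over $\Z$ or $\mathbb Q$. We also do not identify $\cF(T)$ with a bounding cochain on the character variety of $T$.

\section{Background}

\subsection{Tangles}

A \emph{tangle} is a properly embedded unoriented 1-manifold in $B^3$ with four ends NW, SW, SE, NE, taken up to isotopy relative to the boundary. Closed components are allowed. Gluing the mirror of a tangle $S$ to a tangle $T$ gives a link $\ol S\cup T$, with base point at NE. The sum $T+S$ joins the east ends of $T$ to the west ends of $S$. Let $T^\dagger$ be the image of $T$ under the reflection that exchanges east and west.

Let $Q_0$ and $Q_\infty$ be the horizontal and vertical crossingless tangles, and let $Q_n$ have $n$ horizontal half twists. Let $c\subset\partial B^3$ be the circle separating the west ends from the east ends. We fix the handedness of $Q_1$ by requiring that $(-1)$-surgery on $c$ turn $T$ into $Q_2+T$. This tangle is isotopic to $T+Q_2$. The link $\ol{Q}_m\cup Q_n$ is the torus link $T(2,n-m)$, and $\ol Q_m\cup Q_\infty$ is the unknot. Write $\num T=\ol Q_0\cup T$ and $\den T=\ol Q_\infty\cup T$.

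Put $\sigma T=Q_1+T$. Let $\tau T$ be the result of adding a half twist to the two south ends, with the handedness for which $\tau Q_\infty=Q_{-1}$. Note that $\sigma Q_\infty=Q_\infty$ and $\tau Q_0=Q_0$.

A tangle is \emph{arborescent} if it is obtained from copies of $Q_0$ by sums and by the action of the mapping class group of the four-punctured sphere. The \emph{arborescent links} are the links $\num T$ with $T$ arborescent.

\begin{lemma}\label{lem:arb}
Every arborescent tangle is obtained from copies of $Q_0$ using only $\sigma$, $\tau$, and sums.
\end{lemma}

\begin{proof}
The mapping class group is the semidirect product of the normal subgroup $(\Z/2)^2$ of mutations and the stabilizer of NE. The stabilizer is generated by $\sigma$ and $\tau$, and since $(\sigma\tau)^3=1$ they generate it as a monoid. A mutation fixes $Q_0$ and takes a sum to a sum of mutants of the summands. So mutations can be moved inward through any expression until they disappear.
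\end{proof}

\subsection{The Cuspidal Cubic}

Let
\[R=\F[t,x,y]/(y^2-x^3),\qquad \deg t=1,\quad\deg x=2,\quad\deg y=3,\]
and let $C=\Proj R$. The element $t$ vanishes only at a smooth point $p$, and $x$ vanishes only at the cusp. With $\cO(n)=\cO_C(np)$ we have $R_n=H^0(\cO(n))$. By Serre's theorem, coherent sheaves on $C$ are the same as finitely generated graded $R$-modules up to finite-dimensional modules. The even degree part of $R$ is generated by
\[u=t^2,\qquad x,\qquad w=ty.\]
The map $[u:x]\colon C\to\mathbb P^1$ is purely inseparable, so it is a homeomorphism.

Call a coherent sheaf $F$ \emph{perfect} if it locally has projective dimension at most one. In that case the local $\Ext^1$ sheaves of $F$ have finite support and the higher ones vanish. Hence $\Ext^i(F,G)=0$ for $i\ge2$ and all coherent $G$. In particular, a bounded complex with perfect cohomology sheaves is isomorphic in the derived category to the sum of its shifted cohomology sheaves.

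\begin{definition}\label{def:standard}
For a nonzero homogeneous $r\in R$, let $\cO/r$ be the cokernel of $r\colon\cO(-\deg r)\to\cO$. A sheaf is \emph{standard} if it is a direct sum of a vector bundle and sheaves of the forms $\cO/t^n$ and $\cO/x^{2n}$.
\end{definition}

Standard sheaves are perfect. The twist functor
\[\tw(E)=\Cone\big(R\Gamma(C,E)\otimes\cO\to E\big)\]
is an autoequivalence of the category of perfect complexes \cite{ST,BK}.

\subsection{Overview of Singular Instanton Homology}\label{sec:over}

We use the following results from gauge theory.

\begin{enumerate}[label={\bfseries (I\arabic*)}, ref=(I\arabic*), leftmargin=3\parindent]
\item\label{I:tqft} \cite[Sections 3--5]{KM}. An admissible triple $(Y,K,\omega)$ has a relatively $\Z/4$-graded Floer complex. For example, a triple is admissible if $Y$ contains a sphere meeting $K$ in an odd number of points. Cobordisms induce homogeneous maps, which satisfy the composition law on homology. A family of broken metrics over a compact manifold with corners defines a map, and the boundary of this map is the sum of the maps defined by the codimension one faces. For fixed limits, the index of a connection is a constant plus eight times its action, and a bubble uses up at least four dimensions. The gauge group may be enlarged by a group of classes in $H^1(Y;\Z/2)$ that acts freely.

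\item\label{I:exc} \cite[Section 5]{KM}. Suppose that each of two admissible triples contains a separating torus which misses the link and meets $\omega$ once. Cutting along these tori and exchanging two of the pieces does not change the tensor product of the Floer groups.

\item\label{I:skein} \cite[Sections 6--7]{KM}. The three band maps between a link and its two resolutions at a crossing, taken in the appropriate cyclic order, form an exact triangle. More precisely, let $f$ and $g$ be two consecutive band maps at chain level. The composite cobordism has a summand $(S^4,\mathbb{RP}^2)$. When the metric is broken along the neck of this summand, a dimension count shows that the moduli spaces of dimension zero are empty. An interval of metrics therefore gives a null-homotopy $j$ of $gf$, and the map $(f,j)$ to $\Cone(g)$ is a quasi-isomorphism.

\item\label{I:blow} The blow-up formula \cite[Section 9.3]{DK}. Blowing up a cobordism away from its singular set does not change the induced map if the bundle is trivial on the exceptional sphere. If instead $c_1$ is dual to the exceptional sphere, the map is zero.
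\end{enumerate}

For both $H=I^\natural$ and $H=\Khr$ we have
\begin{equation}\label{eq:dims}
\dim H(T(2,n))=|n|\ \text{ for } n\ne0,\qquad\quad \dim H(L\sqcup O)=2\dim H(L),
\end{equation}
where $O$ is a split unknot that carries the base point. For $I^\natural$ these are \cite[Corollary 1.6]{KM} and \cite[Lemma 7.7]{KMTait}. For $\Khr$ the second is due to Shumakovitch \cite{Shu}. The second equation also shows that $\dim H(L)$ does not depend on the base point.

\section{The Sheaf of a Tangle}

Instanton and Khovanov homology will be treated together. This section and the next use only formal properties, which are verified for both theories in Section \ref{sec:verify}.

\subsection{Tangle Categories}

Our $A_\infty$-categories are ungraded, cohomologically unital, and defined over $\F$. The shift functor on modules is therefore the identity. We write distinguished triangles as $A\to B\to B'\to A$.

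\begin{definition}
Let $H$ be $I^\natural$ or $\Khr$. Given an $A_\infty$-category whose objects are tangles, let $\cD$ be the thick subcategory of its derived category generated by the representable modules. We call $\cD$ a \emph{tangle category} for $H$ if the following hold.
\begin{enumerate}[label={\bfseries (C\arabic*)}, ref=(C\arabic*), leftmargin=3\parindent]
\item\label{C:hom} $\dim\Hom(S,T)=\dim H(\ol S\cup T)$. There is a functional $\tr$ on $\End(Q_0)$ such that $\tr(g\circ f)$ is a perfect pairing of $\Hom(T,Q_0)$ with $\Hom(Q_0,T)$ for every $T$.
\item\label{C:skein} A tangle and its two resolutions at a crossing are the vertices of a distinguished triangle. For $Q_1$ the cyclic order is $Q_0\to Q_1\to Q_\infty\to Q_0$.
\item\label{C:fun} The operations $\sigma$ and $\tau$ extend to exact autoequivalences. For each $T$, the operations $S\mapsto T+S$ and $S\mapsto T^\dagger+S$ extend to exact functors $\Phi_T$ and $\Phi^\dagger_T$ with $\Hom(A,\Phi_TB)\cong\Hom(\Phi_T^\dagger A,B)$ for all $A,B\in\cD$.
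\item\label{C:ring} Let $\cR_0=\F$ and $\cR_n=\Hom(Q_0,Q_n)$ for $n>0$, with product $rr'=\sigma^{\deg r'}(r)\circ r'$. Then $\cR_1$ and $\cR_2$ are central in $\cR=\bigoplus\cR_n$. The ring $\cR$ has a further $\Z/2$-grading, called \emph{parity}, in which $\cR_1$ is even and $\cR_4$ has a nonzero odd element.
\end{enumerate}
\end{definition}

Fix a tangle category $\cD$. The first lemma does not use \ref{C:ring}.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item For each $n$ there is a distinguished triangle
\[Q_{n-1}\xrightarrow{\ t\ }Q_n\xrightarrow{\ s_n\ }Q_\infty\longrightarrow Q_{n-1}\]
in which each arrow is the only nonzero morphism between its ends.
\item For each $n$, the objects $Q_{n-1}$ and $Q_n$ generate $\cD$.
\item For $m<n$, composition with $t$ on either side is injective on $\Hom(Q_m,Q_n)$. Automorphisms of $Q_m$ and of $Q_n$ act trivially on this space.
\end{enumerate}
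\end{lemma}

\begin{proof}
(1) Apply powers of $\sigma$ to \ref{C:skein}. The three morphism spaces are one-dimensional. If an arrow vanished, one vertex would be the sum of the other two, and its endomorphisms would have dimension six instead of two.

(2) Resolving crossings reduces any tangle to $Q_0$ and $Q_\infty$ together with split unknots. A split unknot is removed by applying \ref{C:skein} to a kink. Now use (1).

(3) Applying $\Hom(Q_m,-)$ to the triangle containing $Q_n\to Q_{n+1}$ gives an exact triangle of spaces of dimensions $n-m$, $n-m+1$, and $1$. So $t$ is injective, and the other side is similar. Write $\End(Q_n)=\F\cdot1\oplus\F e_n$, where $te_n=0$. For $f\colon Q_m\to Q_n$ we have $te_nf=0$, so $e_nf=0$. In particular $e_mt=0$, so $fe_mt=0$ and $fe_m=0$.
\end{proof}

\begin{proposition}\label{prop:ring}
There is an isomorphism of graded rings $\cR\cong R$.
\end{proposition}

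\begin{proof}
For $r\in\cR_n$ define $\ev(r)\in\F$ by $s_n\circ r=\ev(r)s_0$. This is multiplicative. For $n\ge2$ the proof of Lemma \ref{lem:basic} gives an exact sequence
\[0\to\cR_{n-1}\xrightarrow{t}\cR_n\xrightarrow{\ev}\F\to0.\]
Choose $x\in\cR_2$ and $y\in\cR_3$, each of definite parity, with $\ev(x)=\ev(y)=1$. By induction on degree, the monomials $t^ix^jy^k$ with $k\le1$ form a basis of $\cR$. Since $t$ and $x$ are central, $\cR$ is commutative.

Both $y^2$ and $x^3$ span $\cR_6/t\cR_5$. Hence $x$ is even, and then $y$ must be odd by \ref{C:ring}. Expanding the even element $y^2$ in the basis gives
\[y^2=x^3+a_2x^2t^2+a_4xt^4+a_6t^6,\qquad a_i\in\F.\]
Replacing $x$ by $x+a_4t^2$ makes $a_4=0$. The remaining lower terms form a square, which is absorbed by changing $y$.
\end{proof}

From now on we identify $\Hom(Q_m,Q_n)$ with $R_{n-m}$ for $m<n$.

\begin{definition}
For $A\in\cD$, let $\cF(A)$ be the sheaf on $C$ associated to the graded $R$-module $\bigoplus_{n\ge0}\Hom(Q_{-n},A)$.
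\end{definition}

Thus $\cF(Q_n)=\cO(n)$ and $\cF(Q_\infty)=\cO/t$. A distinguished triangle gives an exact triangle of modules and hence of sheaves. Since $R$ is noetherian, Lemma \ref{lem:basic}(2) shows that the module is always finitely generated, so $\cF(A)$ is coherent. It also shows that $\cF(A)=0$ only if $A=0$. So a morphism $f$ is invertible whenever $\cF(f)$ is.

\begin{lemma}\label{lem:rigid}
If $\theta$ is an autoequivalence with $\theta Q_n\cong Q_{n+k}$ for all $n$, then there is a natural isomorphism $\cF(\theta A)\cong\cF(A)(k)$.
\end{lemma}

\begin{proof}
This is clear for $\theta=\sigma^k$, so assume $k=0$. By Lemma \ref{lem:basic}(3), $\theta$ acts on each $\Hom(Q_m,Q_n)=R_{n-m}$, and it suffices to show that the action is trivial. It fixes $t$. Applying $\theta$ to $rt=tr$ shows that the action does not depend on $m$, so it is a graded automorphism of $R$. Such an automorphism has the form $x\mapsto x+at^2$, $y\mapsto y+bxt+b't^3$ with $a,b,b'\in\F$. The relation $y^2=x^3$ forces $a=b=b'=0$.
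\end{proof}

\subsection{Universal Coefficients}

Call a morphism $g\colon A\to B$ a \emph{ghost} if $\cF(g)=0$. In that case $\cF(\Cone g)$ is an extension of $\cF(A)$ by $\cF(B)$.

\begin{proposition}\label{prop:uct}
If $\cF(A)$ is perfect, then for every $B$ there is a natural exact sequence
\[0\to\Ext^1(\cF A,\cF B)\to\Hom(A,B)\xrightarrow{\ \cF\ }\Hom(\cF A,\cF B)\to0,\]
in which a ghost corresponds to the extension given by its cone.
\end{proposition}

\begin{proof}
We use an Adams resolution, as in \cite{Chr}. Choose $n_0$ so that for $n\ge n_0$ we have $\Hom(Q_{-n},B)=H^0(\cF(B)(n))$ and $H^1(\cF(B)(n))=0$. Starting with $A_0=A$, choose triangles
\[P_i\to A_i\to A_{i+1}\to P_i\]
in which $P_i$ is a finite sum of objects $Q_{-n}$ with $n\ge n_0$, and $P_i\to A_i$ is surjective on $\Hom(Q_{-n},-)$ for all $n\ge n_0$. This is possible by finite generation. The sheaves $\cF(P_i)$ form a resolution of $\cF(A)$ whose terms are acyclic for $\Hom(-,\cF B)$. So applying $\Hom(-,B)$ to the triangles gives a spectral sequence with $E_2^i=\Ext^i(\cF A,\cF B)$. This vanishes for $i\ge2$, and there are no further differentials.

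For convergence, consider the objects $X$ for which there is a $k$ such that every composite $A_i\to A_{i+k}$ is zero on $\Hom(X,-)$. They form a thick subcategory. It contains $Q_{-n_0}$ and $Q_{-n_0-1}$, so it is all of $\cD$. Taking $X=A_i$ shows that $A_i\to A_{i+k}$ is zero for large $k$. Hence the spectral sequence converges to $\Hom(A,B)$.

Finally, a ghost $g$ factors through a map $A_1\to B$. Its class in $\Ext^1$ is the pushout of $0\to\cF A_1\to\cF P_0\to\cF A\to0$ along that map. The induced map of triangles identifies this pushout with $\cF(\Cone g)$.
\end{proof}

\begin{corollary}\label{cor:lift}
Suppose that $\cF(A)$ is perfect. Then the composite of any two ghosts in $\End(A)$ is zero. Every direct sum decomposition of $\cF(A)$ lifts to $A$, and $\cF(B)\cong\cF(A)$ implies $B\cong A$.
\end{corollary}

\begin{proof}
By naturality, a ghost acts as zero on $\Ext^1(\cF A,\cF A)$. So $\End(A)\to\End(\cF A)$ is surjective with square-zero kernel, and idempotents lift. Isomorphisms lift because $\cF$ detects them.
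\end{proof}

\subsection{Twisting the Ends}

Lemma \ref{lem:rigid} gives $\cF(\sigma A)\cong\cF(A)(1)$. The effect of $\tau$ is as follows.

\begin{proposition}\label{prop:tau}
Suppose that $F=\cF(A)$ is perfect and that the complex $\tw(F)$ is the sum of its shifted cohomology sheaves. Then $\cF(\tau A)\cong\bigoplus_i\cH^i(\tw F)$.
\end{proposition}

\begin{proof}
By Corollary \ref{cor:lift}, $\End(Q_0)=\F[e]/(e^2)$. The pairing in \ref{C:hom} is perfect on all of $\cD$ by the five lemma, and after multiplying $\tr$ by a unit of $\End(Q_0)$ we may assume $\tr(1)=0$. Thus $Q_0$ is spherical, and
\[\tau'(A)=\Cone\big(\Hom(Q_0,A)\otimes Q_0\to A\big)\]
is an exact autoequivalence \cite{ST,AL}. We have $\tau'Q_0\cong Q_0$ and $\tau'Q_\infty\cong Q_{-1}$, so $\tau'\tau^{-1}$ fixes $Q_0$ and $Q_{-1}$. By Lemma \ref{lem:basic}(1) it then fixes $Q_\infty$ and every $Q_n$. Lemma \ref{lem:rigid} gives $\cF(\tau A)\cong\cF(\tau'A)$.

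By Corollary \ref{cor:lift} and the Krull--Schmidt theorem we may assume that $F$ is indecomposable. Then so is $\tw(F)$, which therefore has only one nonzero cohomology sheaf. If $\varepsilon\colon H^0(F)\otimes\cO\to F$ is the evaluation map, the two possible cohomology sheaves are given by
\[\cH^{-1}=\ker\varepsilon,\qquad 0\to\operatorname{coker}\varepsilon\to\cH^0\to H^1(F)\otimes\cO\to0.\]
The class of this extension is the image of the tautological class in $\Ext^1(H^1(F)\otimes\cO,F)$. By Proposition \ref{prop:uct} we can write $\Hom(Q_0,A)=H^0(F)\oplus H^1(F)$, where the second summand consists of the ghosts.

\noindent\textbf{Case 1:} $\cH^0=0$. Then $H^1(F)=0$ and $\varepsilon$ is onto, so $\cF(\tau'A)=\ker\varepsilon$.

\noindent\textbf{Case 2:} $\cH^{-1}=0$. Then $A'=\Cone(H^0(F)\otimes Q_0\to A)$ has sheaf $\operatorname{coker}\varepsilon$, and $\tau'A$ is the cone of the ghost $H^1(F)\otimes Q_0\to A\to A'$. By the naturality in Proposition \ref{prop:uct}, the sheaf of this cone is the extension $\cH^0$.
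\end{proof}

\section{Tangle Sums}

\subsection{Linearity}

To compute $\Phi_T$ we need it to respect the action of $R$. Let $\cT\subset\cD$ be the full subcategory of direct summands of finite direct sums of tangles. For a natural transformation $h_A\colon A\to\rho A$, write $h_A^k\colon A\to\rho^kA$ for its iterate.

\begin{definition}
A tangle category is \emph{linear} if it has an exact autoequivalence $\rho$ extending $T\mapsto T+Q_2$ with the following properties.
\begin{enumerate}[label={\bfseries (L\arabic*)}, ref=(L\arabic*), leftmargin=3\parindent]
\item\label{L:h} On $\cT$ there are natural isomorphisms $\Phi_T\rho\cong\rho\Phi_T$. For each $h\in R_2$ there is a natural transformation $h_A\colon A\to\rho A$ on $\cT$ with $h_{Q_0}=h$ and $\Phi_T(h_A)=h_{\Phi_TA}$.
\item\label{L:w} For $w=ty\in\Hom(Q_0,Q_4)$, the map $\cF\Phi_T(w)\colon\cF(T)\to\cF(T)(4)$ agrees with multiplication by $w$ at the generic point of $C$.
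\end{enumerate}
\end{definition}

Here $\cF(\rho A)=\cF(A)(2)$ by Lemma \ref{lem:rigid}. Naturality with respect to $t$ shows that $h_{Q_n}=h$ for all $n$. Naturality with respect to maps $Q_{-n}\to A$ then shows that $\cF(h_A)$ is multiplication by $h$. In the rest of this section $\cD$ is linear.

\begin{lemma}\label{lem:square}
If $A\in\cT$ and $\cF(A)\cong\cO/x^{2n}$, then $x_A^{2n}=0$.
\end{lemma}

\begin{proof}
Since $u$ does not vanish at the cusp, $u_A$ is invertible. By naturality $\xi=(u_A^n)^{-1}x_A^n$ is central in $\End(A)$, and $x_A^{2n}=u_A^{2n}\xi^2$. So we must show that $\xi^2=0$.

Let $K$ be the cone of $x^n\colon Q_{-2n}\to Q_0$, so that $\cF(K)=\cO/x^n$. Multiplication by $(x/u)^n$ embeds $\cO/x^n$ in $\cO/x^{2n}$. Lift this embedding to $i\colon K\to A$. By Corollary \ref{cor:lift}, the cone of $i$ is again $K$. This gives $q\colon A\to K$ which induces the projection $\cO/x^{2n}\to\cO/x^n$ and satisfies $qi=0$. Then $\xi+iq$ is a ghost, so it squares to zero. In characteristic two this says that $\xi^2=(iq)^2=0$.
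\end{proof}

Let $B_m$ be the cone of $t^m\colon Q_{-m}\to Q_0$, so that $\cF(B_m)=\cO/t^m$.

\begin{lemma}\label{lem:killed}
For every tangle $T$, the sheaves $\cF(\Phi_TB_m)$ and $\cF(\Phi^\dagger_TB_m)$ are annihilated by $t^m$.
\end{lemma}

\begin{proof}
By the octahedral axiom, $B_m$ is an iterated extension of $m$ copies of $Q_\infty$. So it suffices to show that $t$ annihilates $\cF(T+Q_\infty)$ for every $T$. We have
\[\ol Q_n\cup(T+Q_\infty)=\den T,\qquad \ol Q_\infty\cup(T+Q_\infty)=\den T\sqcup O.\]
By \eqref{eq:dims}, applying $\Hom(-,T+Q_\infty)$ to Lemma \ref{lem:basic}(1) gives an exact triangle of spaces of dimensions $d$, $d$, and $2d$. The map $t$ between the first two is therefore zero.
\end{proof}

\subsection{The Sheaf of a Tangle Sum}

\begin{theorem}\label{thm:sum}
If $\cF(T)$ and $\cF(S)$ are standard, then
\[\cF(T+S)\cong\big(\cF(T)\otimes\cF(S)\big)\oplus\Tor_1\big(\cF(T),\cF(S)\big).\]
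\end{theorem}

\begin{proof}
Write $F=\cF(T)$ and $\Psi=\cF\Phi_T$. For $r\in R$, let $F/r$ and $F[r]$ be the cokernel and kernel of $r$ acting on $F$. By Corollary \ref{cor:lift}, $S$ is a direct sum of objects $B\in\cT$ for which $G=\cF(B)$ is of one of the three types in Definition \ref{def:standard}. We show in each case that $\Psi(B)\cong(F\otimes G)\oplus\Tor_1(F,G)$.

\medskip
\noindent\textbf{Case 1:} $G$ is a vector bundle of rank $d$.

Choose $P_1\xrightarrow{\alpha}P_0\xrightarrow{\beta}B$ with $\beta\alpha=0$ which induces a presentation of $G$, where the $P_i$ are sums of objects $Q_{-2n}$ with $n$ large. We claim that
\begin{equation}\label{eq:pres}
\Psi(P_1)\to\Psi(P_0)\to\Psi(B)\to0
\end{equation}
is exact. Let $h$ be $u$ or $x$. The presentation of $G$ splits over the affine open set $\{h\ne0\}$. Clearing denominators gives, for large $k$, sheaf maps $j\colon G\to\cF(P_0)(2k)$ and $j'\colon\cF(P_0)\to\cF(P_1)(2k)$ with
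\[\beta j=h^k,\qquad j\beta+\alpha j'=h^k.\]
For large $k$, all the $\Ext^1$ groups from $G$ or $\cF(P_0)$ to $G(2k)$ or $\cF(P_i)(2k)$ vanish. By Proposition \ref{prop:uct}, $j$ and $j'$ then lift to $\cT$, and the two equations hold there with right sides $h_B^k$ and $h^k_{P_0}$. By \ref{L:h}, $\Psi$ takes these right sides to multiplication by $h^k$. So \eqref{eq:pres} is exact over $\{h\neq0\}$. The two open sets cover $C$, which proves the claim.

By \ref{L:h}, $\Psi(Q_{2n})=F(2n)$, and the maps $\Psi(r)$ for $r$ of even degree define a second action of the even degree part of $R$. It commutes with the usual action and agrees with it on $u$ and $x$. Since $C\to\mathbb P^1$ is a homeomorphism, this is a second $\cO$-module structure on the sheaf $F$. By \eqref{eq:pres}, $\Psi(B)$ is the tensor product of $F$ and $G$ with respect to the second structure.

It follows that $\Psi(B)$ is locally isomorphic to $F^{\oplus d}$. So its torsion subsheaf is $F_{\mathrm{tors}}^{\oplus d}\cong F_{\mathrm{tors}}\otimes G$. By \ref{L:w}, the two structures agree on $F/F_{\mathrm{tors}}$, so the quotient of $\Psi(B)$ by its torsion is the vector bundle $(F/F_{\mathrm{tors}})\otimes G$. Any extension of a vector bundle by a torsion sheaf splits. Thus $\Psi(B)\cong F\otimes G$.

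\medskip
\noindent\textbf{Case 2:} $G=\cO/t^m$, so that $B\cong B_m$.

Let $X=\Psi(B_m)$, and for $k\le m$ let $X_k=\cF(\Phi_T^\dagger B_k)$. By Lemma \ref{lem:killed}, these are modules of finite length over the discrete valuation ring $\cO_{C,p}$, and they are annihilated by $t^m$. In particular they are perfect. Proposition \ref{prop:uct} and \ref{C:fun} give
\begin{align*}
2\len(X/t^k)&=\dim\Hom(B_k,\Phi_TB_m)=\dim\Hom(\Phi_T^\dagger B_k,B_m)=2\len X_k,\\
\len X_k&=\dim\Hom(\Phi_T^\dagger B_k,Q_0)=\dim\Hom(B_k,T)=\len(F/t^k)+\len F[t^k].
\end{align*}
A module annihilated by $t^m$ is determined by the lengths of its quotients by $t^k$ for $k\le m$. The module $F/t^m\oplus F[t^m]$ has the lengths just computed, so it is isomorphic to $X$.

\medskip
\noindent\textbf{Case 3:} $G=\cO/x^{2m}$.

By Corollary \ref{cor:lift}, $B$ is the cone of $x^{2m}\colon Q_0\to Q_{4m}$. So $\Phi_TB$ is the cone of $x_T^{2m}$. Decompose $T$ into summands $A$ whose sheaves are of the three types. By naturality, $\Phi_TB$ is the sum of the cones of the maps $x_A^{2m}$. We compute the sheaf of each cone.

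If $\cF(A)$ is a vector bundle or is supported at $p$, then $x^{2m}$ is injective on it, and the cone has sheaf $\cF(A)/x^{2m}$. If $\cF(A)=\cO/x^{2n}$ with $n\le m$, then $x_A^{2m}=0$ by Lemma \ref{lem:square}, and the cone has sheaf $(\cO/x^{2n})^{\oplus2}$. If $n>m$, the sheaf of the cone is an extension of $\cO/x^{2m}$ by itself. Lemma \ref{lem:square} and \ref{L:h} give $x^{2m}_{\Phi_TB}=\Phi_T(x_B^{2m})=0$. So this is an extension of modules over the ring $\cO/x^{2m}$, and it splits. In every case the result is $\cF(A)/x^{2m}\oplus\cF(A)[x^{2m}]$, as required.
\end{proof}

\section{The Khovanov and Instanton Categories}\label{sec:verify}

\subsection{The Khovanov Category}

\begin{proposition}\label{prop:kh}
There is a linear tangle category for $\Khr$.
\end{proposition}

\begin{proof}
Consider Bar-Natan's category of crossingless four-ended tangles and dotted cobordisms over $\F$ \cite{BN}. Let $\nu$ take a dotted cobordism to the sum of all ways of erasing one dot. In characteristic two this respects the local relations. It is a derivation for composition and for planar gluing. So its kernel is a subcategory which is closed under gluing and contains all undotted cobordisms.

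The complex of a tangle diagram and the homotopy equivalences for Reidemeister moves involve only undotted cobordisms. We therefore obtain a dg category of tangles in which $\hom(S,T)$ is the kernel of $\nu$ on the Khovanov complex of $\ol S\cup T$. This kernel is isomorphic to the reduced complex \cite{Shu}. Forget the gradings, and choose the convention for resolving crossings so that the cyclic order in \ref{C:skein} is the stated one. The choice only replaces links by their mirrors.

Conditions \ref{C:skein} and \ref{C:fun} hold by construction, with the functors given by gluing. Let $\tr$ vanish on the identity and take the value $1$ on the sum of the dots on the two sheets. The pairing in \ref{C:hom} need only be checked on $Q_0$ and $Q_\infty$, and it is perfect because the composite of the two saddles is this sum of dots.

The tangle sum is a monoidal structure, and the product in $\cR$ is given by placing morphisms side by side. Let $r$ be a nonzero element of $\cR_1$ or $\cR_2$ that is homogeneous for the homological grading. Placing the identity of $Q_n$ on either side of $r$ gives two nonzero classes of the same homological degree. They are equal, because $\Khr$ of the unknot and of the Hopf link has dimension at most one in each degree. So $r$ is central. Parity is given by the homological grading, normalized so that $t$ is even, and $\Khr(T(2,4))$ has classes of both parities. This proves \ref{C:ring}.

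Finally let $\rho(A)=A+Q_2$. Any $r\in R$ of even degree defines a natural transformation $r_A$, by placing $r$ to the east of the identity of $A$. It commutes with every $\Phi_T$, and $\cF(r_A)$ is multiplication by $r$. This gives \ref{L:h} and \ref{L:w}.
\end{proof}

\subsection{A Symmetric Model for \texorpdfstring{$I^\natural$}{Instanton Homology}}

The earring in the definition of $I^\natural$ lies on one side of a Conway sphere. In order to compose morphisms we replace it by the three-strand link in $S^1\times S^2$ used in \cite{KMyaft}.

Let $\Sigma_0=(S^2,\{q_1,q_2,q_3\})$. It carries exactly one flat connection with traceless meridians. This connection is irreducible, and its adjoint cohomology vanishes. Put $M=S^1\times\Sigma_0$ and $N=D^2\times\Sigma_0$. For a pointed link $L$, let $L\#M$ be the connected sum of $(S^3,L)$ and $M$ at the base point and a point of $S^1\times\{q_1\}$.

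For a tangle $T$, form $Y_T$ by gluing $[0,1]\times\Sigma_0$ to $(B^3,T)$, identifying a disk about $(0,q_1)$ with a disk about NE. Its boundary is $\Sigma=(S^2,5)\sqcup\Sigma_0$, and
\[\ol Y_S\cup_\Sigma Y_T=(\ol S\cup T)\#M.\]
We allow gauge transformations to change sign across the sphere $\{\frac12\}\times\Sigma_0$ in each $Y_T$. On cobordisms we do the same across the hypersurfaces swept out by these spheres, including $D^1\times\Sigma_0\subset N$. On $L\#M$ this enlarges the gauge group by the generator $\phi$ of $H^1(S^1\times S^2;\Z/2)$. This class acts freely on flat connections, because they are irreducible on $\Sigma_0$. Let $J(L)$ be the resulting Floer homology. It has a relative $\Z/2$-grading. Before perturbation, its critical set consists of the traceless representations of $L$ that send the meridian at the base point to a fixed element.

\begin{lemma}\label{lem:J}
$\dim J(L)=\dim I^\natural(L)$.
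\end{lemma}

\begin{proof}
Let $I(L\#M)$ be the Floer homology for the usual gauge group. Let $I^\omega(L\#M)$ be the version in which $\omega$ is an arc from $q_1$ to $q_2$ in a copy of $\Sigma_0$. Closing up a path from a connection to its twist by $\phi$ changes $w_2$ on $S^1\times(L\#M)$ by the dual of $\Sigma_0$. This sphere has square zero and meets the singular set three times. So the action lies in $\frac14+\frac12\Z$, and $\phi$ has degree $2$ modulo $4$. Hence $\dim I(L\#M)=2\dim J(L)$.

Next we use Floer's excision argument along $\Sigma_0$. The product of $\Sigma_0$ with a pair of pants makes $I(M)\oplus I^\omega(M)$ into a ring, whose unit is given by $N$. It also makes $I(L\#M)\oplus I^\omega(L\#M)$ into a module over this ring. Each summand of the ring has two generators, exchanged by $\phi$. The flat connections on the product cobordism are regular, and they are the only instantons of index zero. So the ring is the group algebra of a group of order four, and multiplication by a generator of $I^\omega(M)$ shows that $I(L\#M)\cong I^\omega(L\#M)$.

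Finally, consider a solid torus around the first strand of $L\#M$ which contains the summand $L$. Exchange it with a neighborhood of one component of the Hopf link. By \ref{I:exc}, $I^\omega(L\#M)\cong I^\omega(M)\otimes I^\natural(L)$, which has dimension $2\dim I^\natural(L)$.
\end{proof}

\subsection{The Instanton Category}\label{sec:inst}

Let $\hom(S,T)$ be the Floer complex of $\ol Y_S\cup Y_T$. Given tangles $T_0,\dots,T_n$, take a $(2n+2)$-gon $P$ with alternate sides $e_0,\dots,e_n$, and form
\[W=(P\times\Sigma)\cup\bigcup_i(e_i\times Y_{T_i}).\]
This is a cobordism from the union of the $\ol Y_{T_{i-1}}\cup Y_{T_i}$ to $\ol Y_{T_0}\cup Y_{T_n}$. An arc in $P$ from $e_i$ to $e_j$ determines a separating hypersurface $\ol Y_{T_i}\cup Y_{T_j}$, and disjoint arcs give disjoint hypersurfaces. Stretching along them gives a family of broken metrics over the associahedron of dimension $n-2$.

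Choose these families and their perturbations by induction on $n$, so that on each face they agree with the product of the earlier choices. This is possible because the spaces of metrics and perturbations are contractible. Let $\mu^1$ be the Floer differential, and let $\mu^n$ count the isolated instantons over the family. Every end and every hypersurface is admissible, so there are no reducible solutions. By \ref{I:tqft}, the faces of the associahedron give the $A_\infty$-relations. The 4-manifold $[0,1]\times Y_T$ defines a class in $J(\ol T\cup T)$. It is a unit, because gluing it into an input of the cobordism for $\mu^2$ gives a cylinder. Let $\cD$ be the resulting triangulated category.

We need two variations of this construction.

\medskip
\noindent\textbf{Cobordisms.} Let $V$ be a cobordism relative to the boundary from $Y_T$ to $Y_{T'}$. Use it in place of the last piece $e_n\times Y_{T_n}$ of $W$. Arcs may now end on either side of $V$, so $V$ behaves as one more input, and the families are again associahedra. They define a morphism of $A_\infty$-modules $\hom(-,T)\to\hom(-,T')$ whose linear term is the usual cobordism map. Inserting two cobordisms, and including the length of the neck between them as a parameter, gives a homotopy from the composite of their morphisms to the morphism of their composite. In particular, taking cylinders shows that the module $\hom(-,T)$ is independent of all choices, up to isomorphism in $\cD$.

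\medskip
\noindent\textbf{Functors.} Let $Z$ be a copy of $[0,1]\times\Sigma$ in which the strands through NW, SW, and SE have been replaced by a tangle. Insert $Z$ into $W$ along an arc of $P$ that runs from one input to the output. The same associahedra make the Floer complexes of $\ol Y_{S'}\cup Z\cup Y_S$ into an $A_\infty$-bimodule. For fixed $S$ it is the module represented by $Z\cup Y_S$, and for fixed $S'$ it is the module represented by $\ol Z\cup Y_{S'}$. So it defines exact functors $\Phi_Z$ and $\Phi_Z^\dagger$ on $\cD$. Both $\Hom(A,\Phi_ZB)$ and $\Hom(\Phi^\dagger_ZA,B)$ are the homology of the bimodule evaluated on $A$ and $B$.

On morphisms between tangles, $\Phi_Z$ is the cobordism map that attaches $[0,1]\times Z$ along $\Sigma$. Therefore, on $\cT$, gluing two such $Z$ corresponds to composing their functors, and a cobordism from $Z$ to $Z'$ relative to the boundary induces a natural transformation $\Phi_Z\to\Phi_{Z'}$. Each of these statements follows from the composition law, because the two maps being compared are induced by the same 4-manifold. The cobordism is allowed to have an additional incoming end, labeled by a fixed Floer homology class.

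\medskip
Define $\sigma$, $\tau$, and $\Phi_T$ by taking $Z$ to be a half twist, or the tangle $Z_T$ with $Z_T\cup Y_S=Y_{T+S}$. The first two are equivalences, since the opposite half twists give inverses on $\cT$. Put $\rho=\sigma^2$.

Attach a $(-1)$-framed 2-handle to $[0,1]\times\Sigma$ along $c$. Its core, together with the disk bounded by $c$ that contains NW and SW, forms a sphere $S_c$. This cobordism gives two natural transformations $h^0_A,h^1_A\colon A\to\rho A$ on $\cT$. For the first we use the trivial bundle, and for the second the bundle with $c_1$ dual to $S_c$.

\begin{lemma}\label{lem:handle}
The transformations $h^0$ and $h^1$ commute with every $\Phi_T$, as in \ref{L:h}. The morphism $h^0_{Q_\infty}$ is invertible, and $h^0_{Q_0}$ and $h^1_{Q_0}$ form a basis of $\Hom(Q_0,Q_2)$.
\end{lemma}

\begin{proof}
The copies of $c$ in the two ends of $Z_T$ are joined by an annulus that passes around the ball containing $T$ and misses all the strands. So the two surgeries agree, which gives $\Phi_T\rho\cong\rho\Phi_T$, and the two handle attachments agree. The two spheres $S_c$ differ by the boundary of that ball, so the bundles agree as well.

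In $Y_{Q_\infty}$ the curve $c$ bounds a disk missing the strands, so the cobordism is a blown-up cylinder. By \ref{I:blow}, $h^0_{Q_\infty}$ is invertible and $h^1_{Q_\infty}=0$. For the nonzero morphism $s_0\colon Q_0\to Q_\infty$, naturality gives
\begin{equation}\label{eq:h}
\rho(s_0)\circ h^0_{Q_0}\ne0,\qquad\rho(s_0)\circ h^1_{Q_0}=0.
\end{equation}

It remains to see that $h^1_{Q_0}\neq0$. It is the relative invariant of the boundary sum of $N$ with the disk bundle of Euler number $-1$ over $S^2$, which is singular along two fibers. The complement of these fibers has cyclic fundamental group, generated by a meridian, so there is exactly one flat connection. It is regular and has index zero, because the double branched cover of the disk bundle is simply connected and negative definite. Every other instanton with the same limit has positive action and hence positive index. The complex of the Hopf link has two nondegenerate generators and zero differential, so $h^1_{Q_0}\neq0$.
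\end{proof}

\begin{proposition}\label{prop:inst}
$\cD$ is a tangle category for $I^\natural$, and it satisfies \ref{L:h}.
\end{proposition}

\begin{proof}
Condition \ref{C:fun} was established above. The dimensions in \ref{C:hom} come from Lemma \ref{lem:J}. Let $\tr$ be given by $[0,1]\times Y_{Q_0}$ with its boundary regarded as incoming. Gluing it to the output of $\mu^2$ gives a cylinder with both ends incoming, which induces the perfect duality pairing.

For \ref{C:skein}, two consecutive bands define module morphisms $f$ and $g$. Their composite is homotopic to the morphism of the composite cobordism, and we continue this homotopy by stretching the neck of the summand $(S^4,\mathbb{RP}^2)$. The dimension count in \ref{I:skein} involves only this summand and its neck, so it applies to each of our families. The result is a null-homotopy $j$ of $gf$ as a morphism of modules. The linear term of the morphism $(f,j)$ is the quasi-isomorphism of \ref{I:skein}. So the triangle is distinguished.

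To check the cyclic order, note that the opposite order would give a triangle $Q_3\to Q_2\to Q_\infty\to Q_3$. Its arrows would be nonzero, as in Lemma \ref{lem:basic}. Applying $\Hom(Q_0,-)$ would give dimensions $3$, $2$, and $1$, so $\rho(s_0)$ would annihilate $\Hom(Q_0,Q_2)$. This contradicts \eqref{eq:h}.

For \ref{C:ring}, the band that adds a crossing between NW and SW can be placed in $[0,1]\times\Sigma$. It gives a natural transformation $A\to\sigma A$ which equals $t$ on each $Q_n$, so $t$ is central. The transformations $h^0$ and $h^1$ commute with $\sigma=\Phi_{Q_1}$, so $\cR_2$ is central. The relative $\Z/2$-gradings define a parity on $\cR$ when we declare each $t^n$ to be even. The critical set for $T(2,4)$ consists of two points and a circle. It is Morse--Bott, because the double branched cover is a lens space. Since $\dim\cR_4=4$, the circle contributes classes of both parities.

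Finally, \ref{L:h} follows from Lemma \ref{lem:handle} by taking linear combinations.
\end{proof}

\subsection{Linearity at the Generic Point}

We have no cobordism that represents $w$, so \ref{L:w} needs a different argument. We show that morphisms which do come from cobordisms generate $\cF(T)$ at the generic point.

For a pointed link $L$, take the boundary sum of $[0,1]\times(S^3,L)$ with a copy of $N$ at its incoming end. This is a cobordism $V_L$ from $L\#M$ to $(S^3,L)$. Adding a second copy of $N$ at the outgoing end gives a cobordism from $L\#M$ to itself. Let $\chi\colon J(L)\to J(L)$ be the induced map. It commutes with all cobordisms supported away from the base point, in particular with band maps and with the action of $t$ and $x$.

\begin{lemma}\label{lem:chi}
For every tangle $T$, the generic stalk of $\cF(T)$ is spanned over the function field of $C$ by the classes $\chi(f)$ with $f\in\Hom(Q_{-2n},T)$ and $n\geq0$.
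\end{lemma}

\begin{proof}
First consider $L=T(2,4)$. A flat connection on the cobordism for $\chi$ consists of one on $(S^3,L)$ together with a gluing parameter for each copy of $N$. Over the irreducible representation these form a torus, which maps bijectively to the product of the critical circles at the two ends. The torus is regular, because the cobordism has the same second adjoint cohomology as $(S^3,L)$, which is zero. Perturb each circle slightly to leave two critical points. Then the entry of $\chi$ from the minimum to the maximum counts one point of the torus, since instantons of higher action have higher index. The differential vanishes, so $\chi$ is nonzero on $R_4$ and reverses parity there.

Since $R_1=\F t$, the class $\chi(t^4)=t^3\chi(t)$ is both odd and even. So $\chi(t)=0$, and $\chi$ vanishes on polynomials in $t$ and $x$ of positive degree. Hence $\chi(w)$ is a nonzero even element of $R_4$, that is, a nonzero polynomial in $t$ and $x$.

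For any $T$, the map $\chi$ acts on the generic stalk of $\cF(T)$, linearly over $\F(x/u)$. Let $\eta$ be multiplication by $w/u^2$, and put
\[\Theta_T=\chi\eta+\eta\chi.\]
For $T=Q_0$ this is multiplication by $\chi(w)/u^2$, so it is invertible. For $T=Q_\infty$ the stalk is zero. The operators $\Theta_T$ commute with the exact triangles of \ref{I:skein}. By the five lemma and the induction in Lemma \ref{lem:basic}(2), $\Theta_T$ is invertible for every $T$. So the stalk is the sum of the images of $\chi$ and $\eta\chi$.
\end{proof}

\begin{theorem}\label{thm:inst}
$\cD$ is a linear tangle category for $I^\natural$.
\end{theorem}

\begin{proof}
Only \ref{L:w} remains. Let $Q=Q_{-2n}$, let $L=\ol Q\cup T$, and let $f\in J(L)=\Hom(Q,T)$. Regard $V_L$ as a cobordism relative to the boundary from $(B^3,Q)$ to $(B^3,T)$, with an additional incoming end labeled by $f$. Extending it by a product gives a cobordism from $Z_Q$ to $Z_T$, and so a natural transformation $\psi\colon\Phi_Q\to\Phi_T$ on $\cT$. It commutes with $\rho$, since it is supported away from the annulus in the proof of Lemma \ref{lem:handle}.

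The component $\psi_{Q_0}\colon Q\to T$ is the relative invariant of the boundary sum of $V_L$ with $[0,1]^2\times\Sigma_0=N$. That is, $\psi_{Q_0}=\chi(f)$. Naturality with respect to $w\colon Q_0\to Q_4$ gives
\[\Phi_T(w)\circ\chi(f)=\rho^2(\chi(f))\circ\Phi_Q(w).\]
Here $\Phi_Q(w)=w$, because $\Phi_Q\cong\sigma^{-2n}$ on $\cT$. So the $\cO$-linear maps $\cF\Phi_T(w)$ and $w$ agree on the section $\chi(f)$. By Lemma \ref{lem:chi} they agree at the generic point.
\end{proof}

\section{Arborescent Links}

\subsection{The Complex of an Arborescent Tangle}

\begin{definition}\label{def:E}
Given an expression for an arborescent tangle as in Lemma \ref{lem:arb}, define a perfect complex on $C$ by the rules
\[E(Q_0)=\cO,\qquad E(\sigma T)=E(T)(1),\qquad E(\tau T)=\tw E(T),\]
\[E(T+S)=E(T)\otimes^{L}E(S).\]
\end{definition}

\begin{proposition}\label{prop:standard}
The cohomology sheaves of $E(T)$ are standard, and $E(T)$ is the sum of its shifted cohomology sheaves.
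\end{proposition}

\begin{proof}
Let $\Gamma$ be the group scheme of automorphisms of $R$ that fix $t$ and act by
\[x\mapsto\lambda^2x+a^2t^2,\qquad y\mapsto\lambda^3y+\lambda^2a\,xt+b\,t^3,\]
where $\lambda$ is invertible and $a^4=b^2=0$. These substitutions preserve the relation $y^2=x^3$. The sheaves $\cO$ and $\cO(1)$ are $\Gamma$-equivariant. Derived tensor products, $R\Gamma(C,-)$, and the evaluation map in the definition of $\tw$ can all be formed equivariantly. So every cohomology sheaf $F$ of $E(T)$ is $\Gamma$-equivariant.

The projection $x\colon C\setminus\{p\}\to\mathbb A^1$ is a torsor for the normal subgroup $\{\lambda=1,\ a=0\}$. So away from $p$, the sheaf $F$ is pulled back from a finitely generated $\F[x]$-module $F_0$, which is equivariant for the quotient group. The action of $\lambda$ makes $F_0$ graded, so its torsion is supported at $x=0$.

Write the action of $a$ on $F_0$ as $\sum_{i=0}^3a^iD_i$, and let $D=D_2$. The group law gives $D^2=0$, and the formula $x\mapsto x+a^2$ gives $Dx+xD=1$. It follows that $D$ commutes with $x^2$ and that $F_0=\ker D\oplus x\ker D$. Thus $F_0$ is induced from the $\F[x^2]$-module $\ker D$. It is therefore a sum of a free module and modules $\F[x]/(x^{2n})$.

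Since $p$ is a smooth point, the torsion of $F$ at $p$ is a sum of sheaves $\cO/t^n$. We conclude that $F/F_{\mathrm{tors}}$ is locally free, so it splits off, and $F$ is standard. The last claim holds because standard sheaves are perfect.
\end{proof}

\begin{theorem}\label{thm:formula}
For every arborescent tangle $T$, both $I^\natural(\num T)$ and $\Khr(\num T)$ have the same dimension as the hypercohomology $\mathbb H^*(C,E(T))$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:kh} and Theorem \ref{thm:inst}, each theory $H$ has a linear tangle category. We claim that in either one,
\[\cF(T)\cong\bigoplus_i\cH^i(E(T)).\]
This is proved by induction on the expression for $T$. It holds for $Q_0$. It is preserved by $\sigma$ by Lemma \ref{lem:rigid}, by $\tau$ by Proposition \ref{prop:tau}, and by sums by Theorem \ref{thm:sum}. At each step, Proposition \ref{prop:standard} supplies the hypotheses and lets us replace the complexes by the sums of their cohomology sheaves. Proposition \ref{prop:uct} now gives
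\[\dim H(\num T)=\dim\Hom(Q_0,T)=h^0(\cF(T))+h^1(\cF(T))=\dim\mathbb H^*(C,E(T)).\qedhere\]
\end{proof}

\subsection{Collapse and Computations}

\begin{theorem}\label{thm:collapse}
For every arborescent link $L$, the Kronheimer--Mrowka spectral sequence over $\F$ collapses at the Khovanov page. Thus $I^\natural(L;\F)\cong\Khr(\ol L;\F)$.
\end{theorem}

\begin{proof}
The dimension of $\Khr$ is unchanged by mirroring, and neither dimension depends on the base point. By Lemma \ref{lem:arb} and Theorem \ref{thm:formula}, the Khovanov page has the same dimension as the limit. So every later differential vanishes.
\end{proof}

\begin{corollary}\label{cor:count}
Let $L$ be an arborescent link and $\pi$ a small perturbation for which $R^\natural_\pi(L)$ is nondegenerate. Then $|R^\natural_\pi(L)|\ge\dim\Khr(L;\F)\ge\rank\Khr(L;\Z)$.
\end{corollary}

\begin{proof}
The points of $R^\natural_\pi(L)$ generate a complex with homology $I^\natural(L;\F)$.
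\end{proof}

\begin{exmp}
The rational tangle of slope $r=a/b$, with $b>0$, is obtained from $Q_0$ using only $\sigma$ and $\tau$. Its complex is indecomposable, so up to shift it is a vector bundle $E_r$, of rank $b$ and degree $a$. For a Montesinos link, Theorem \ref{thm:formula} reads
\[\dim I^\natural(M(r_1,\dots,r_n))=h^0(E_{r_1}\otimes\dots\otimes E_{r_n})+h^1(E_{r_1}\otimes\dots\otimes E_{r_n}).\]
By Riemann--Roch, $|h^0-h^1|$ is the determinant of the link. For the knot $P(-2,3,5)$ studied in \cite{Smith}, the bundle has rank $30$ and degree $1$, and the known dimension $7$ splits as $h^0=4$ and $h^1=3$.
\end{exmp}

\begin{exmp}
Let $a\ge2$ be even, and let $b,b'>a$ be odd. Manion showed that the integral reduced Khovanov homology of $P(-a,b,b')$ is free of rank $a^2+(b-a)(b'-a)$ \cite{Man}. Hence
\[\dim I^\natural(P(-a,b,b');\F)=a^2+(b-a)(b'-a).\]
For $a=2$ and $b=3$ this recovers the dimension $b'+2$ found in \cite{LZ,Wue}.
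\end{exmp}

\end{document}
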